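\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\RLM}{\mathrm{RLM}}
\newcommand{\Dh}{\mathrm{DH}}

\title{A discrete algebraic K\"ahler--Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define a discrete-time K\"ahler--Ricci flow on the filtrations of the anticanonical ring of a log Fano pair. From any initial filtration, the flow produces a special valuation in one step, and it reaches the S-equivalence class of the soliton degeneration in finitely many steps. The proof uses a criterion for finite generation, which also answers a question of Blum, Liu, Xu and Zhuang on weighted stability thresholds.
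\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

The ground field is algebraically closed of characteristic $0$.

\section{Introduction}

The Hamilton--Tian Conjecture, proved in \cite{CW,Bam}, is a statement about dynamics: on a Fano manifold, the K\"ahler--Ricci flow carries every initial metric to a soliton. Its algebraic counterpart \cite{HL,BLXZ} describes the destination. On a log Fano pair $(X,\Delta)$, a unique valuation $v_*$ computes the minimum $h(X,\Delta)$ of the $\bH^{\rm NA}$-functional. It degenerates the pair to a K-semistable triple $(X_*,\Delta_*,\xi)$, which has a unique K-polystable degeneration. In this note we construct an algebraic evolution that leads to this destination from arbitrary initial data.

On metrics $\phi$ on $-K_X$, the flow is $\dot\phi=\log({\rm MA}(\phi)/\mu_\phi)$, where $\mu_\phi=e^{-\phi}/\int e^{-\phi}$. A natural time step is $\psi-\phi=\log({\rm MA}(\phi)/\mu_\psi)$. This is the Euler--Lagrange equation of
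\[
\psi\longmapsto-\log\int e^{-\psi}+\int e^{-(\psi-\phi)}{\rm MA}(\phi).
\]
Guided by this formula, for linearly bounded filtrations $\F,\G$ of $R=\bigoplus_m H^0(-mr(K_X+\Delta))$ we set
\begin{equation}\label{e:H}
\bH_\F(\G):=\bL(\G)-\bL(\F)+\int_\R e^{-\lambda}\,\RLM_{\G,\F}(d\lambda)-1 .
\end{equation}
Here $\bL=\bL^{\rm NA}$, and $\RLM_{\G,\F}$ is the limit distribution of the normalized differences $\ord_\G-\ord_\F$; see Section \ref{s:prelim}. We call a valuation $v$ \emph{special} if it is quasi-monomial, $\gr_vR$ is finitely generated, and the induced degeneration $(X_v,\Delta_v)$ is klt. The trivial valuation is included.

\begin{thm}\label{t:step}
Let $\F$ be any linearly bounded filtration. Then $\bH_\F$ has exactly one minimizer of the form $\F_v+c$, where $v$ is a valuation with finite log discrepancy and $c\in\R$. The valuation $v$ is special.
\end{thm}

We denote this minimizer by $P(\F)$. The \emph{flow} starting at $\F_0$ is the sequence
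\[
\F_k:=P(\F_{k-1})=\F_{v_k}+c_k\qquad(k\ge1).
\]
By Theorem \ref{t:step}, it gives a canonical sequence of log Fano degenerations $(X_k,\Delta_k):=(X_{v_k},\Delta_{v_k})$, even if $\F_0$ is not finitely generated. Our main result describes its long time behavior.

\begin{thm}\label{t:main}
For every log Fano pair and every initial filtration $\F_0$, the following hold.
\begin{enumerate}
\item The sequence $h(X_k,\Delta_k)$ is non-decreasing, and equals $h(X,\Delta)$ for $k\gg0$.
\item There is a constant $C$ such that $|v_k(s)-kv_*(s)|\le Cm$ for all $k,m\ge1$ and all $s\in R_m\setminus\{0\}$.
\item For $k\gg0$, the pair $(X_k,\Delta_k)$ is a $\xi$-equivariant special degeneration of $(X_*,\Delta_*)$. The triple $(X_k,\Delta_k,\xi)$ is K-semistable and has the same K-polystable degeneration as $(X_*,\Delta_*,\xi)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:ss}
If $(X,\Delta)$ is K-semistable, then $v_k$ is eventually constant, with K-semistable degeneration. If $(X,\Delta)$ is K-stable, then $v_k$ is eventually trivial.
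\end{cor}

The finite generation in Theorem \ref{t:step} comes from the following criterion. We write $A=A_{X,\Delta}$, and $\bE$ for the Monge--Amp\`ere energy.

\begin{thm}\label{t:crit}
Let $v$ be a valuation with $A(v)<\infty$. Suppose that there is $\varepsilon>0$ such that
\begin{equation}\label{e:crit}
\bL(\G)-A(v)\ge\varepsilon\big(\bE(\G)-\bE(\F_v)\big)\qquad\text{whenever }\F_v\le\G\le\F_v+1 .
\end{equation}
Then $v$ is special.
\end{thm}

The criterion also answers \cite[Question 5.3]{BLXZ}. The case where $v$ is quasi-monomial and either $v$ is a twist of $v_0$ or $v_0$ comes from the torus is \cite[Theorem 5.4]{BLXZ}.

\begin{thm}\label{t:question}
Let $\T<{\rm Aut}(X,\Delta)$ be a torus, $v_0$ a $\T$-invariant quasi-monomial valuation, and $g\colon\R\to\R_{>0}$ a continuous function. If $\delta_{g,\T}(X,\Delta,v_0)\le1$, then every valuation computing it is special. In particular, its associated graded ring is finitely generated.
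\end{thm}

\begin{rem}
For the trivial filtration $\F$, Theorem \ref{t:step} is due to \cite{HL,BLXZ}. We use that case, the convexity and boundedness theorems of \cite{BLXZ}, and the finite generation theorem of \cite{LXZ} as inputs.

Defining a flow by successive minimization is De Giorgi's method of minimizing movements \cite{AGS}. An analytic discretization of the K\"ahler--Ricci flow is the Ricci iteration of \cite{Rub}. Li and Xu \cite{LX14} replace a test configuration by a special one through the minimal model program. The map $P$ is a different procedure, which involves no choices and applies to all filtrations. Proving termination through a monotone invariant with finitely many values is the principle of Langton's algorithm \cite{Lan}.

Our results are purely algebraic and concern discrete time. We do not construct a continuous-time limit, and we do not prove a comparison with the analytic flow, which serves only to motivate \eqref{e:H}. For algebraic descriptions of the analytic flow, see \cite{CSW,DS} and the recent preprint \cite{Asy}.
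\end{rem}

\subsection{Outline of the proof}\

Step 1: The integral in \eqref{e:H} is uniformly convex along geodesics, so minimizing sequences are Cauchy. They may be chosen to consist of translates of valuations, and such Cauchy sequences converge uniformly. This gives $P(\F)$ in Section \ref{s:exist}.

Step 2: The finite generation argument in \cite{BLXZ} needs a basis compatible with three filtrations: the reference filtration, the minimizer and an auxiliary divisor. Such a basis need not exist. In Section \ref{s:fg} we use the reference filtration only to obtain \eqref{e:crit}, after which only two filtrations remain.

Step 3: In Section \ref{s:flow} we show that $h(X_k,\Delta_k)$ lies between the minimum values of two consecutive steps. The pairs $(X_k,\Delta_k)$ are therefore bounded, so their $h$-invariants stabilize. From then on, uniqueness of the minimizer forces each step to be a translation by $v_*$.

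\section{Preliminaries}\label{s:prelim}

\noindent{\bf Notation and Conventions:} We use the terminology of \cite{BLXZ}. Fix an $n$-dimensional log Fano pair $(X,\Delta)$, with $r(K_X+\Delta)$ Cartier. All valuations have finite log discrepancy. All filtrations of $R$ are multiplicative and linearly bounded. Asymptotic invariants may be computed in sufficiently divisible degrees.

\subsection{Filtrations}
We write $\F\le\G$ if $\ord_\F\le\ord_\G$. A real number $c$ also denotes the filtration of constant order $cmr$ on $R_m\setminus\{0\}$. In particular, $0$ is the trivial filtration. The scaling $t\F$ has order function $t\ord_\F$, and the sum of two filtrations is
\[
(\F+\G)^\lambda R_m=\sum_{a+b\ge\lambda}\F^aR_m\cap\G^bR_m .
\]
There is a basis $(s_i)$ of $R_m$ compatible with both $\F$ and $\G$. It is compatible with $\F+\G$, and orders add on it. The filtrations $(1-t)\F+t\G$ form the geodesic of \cite[Section 3.1]{BLXZ}.

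Let $\lambda^m(\G,\F)$ be the vector of the numbers $(\ord_\G s_i-\ord_\F s_i)/mr$, in decreasing order. Its entries equidistribute as $m\to\infty$ to a compactly supported probability measure $\RLM_{\G,\F}$; see \cite{CM}. We put $\Dh_\G=\RLM_{\G,0}$, and
\[
d_p(\G,\F)^p=\int|\lambda|^p\,\RLM_{\G,\F}(d\lambda),\qquad
\Phi^\tau_\F(\G)=\int e^{-\lambda/\tau}\,\RLM_{\G,\F}(d\lambda),\qquad\Phi_\F=\Phi^1_\F .
\]
The energy $\bE(\G)$ is the barycenter of $\Dh_\G$. It is additive.

For a valuation $v$, the support of $\Dh_{\F_v}$ is an interval $[0,T(v)]$ by \cite[Section 2.1]{BLXZ}. We have $T(v)\le A(v)/\alpha(X,\Delta)$ with $\alpha(X,\Delta)>0$; see \cite{BJ}.

\subsection{The functional $\bL$}
Let $I^{(\lambda)}_m$ be the base ideal of $\G^{\lambda mr}R_m$. We use the following facts from \cite[Lemma 3.8, Remark 3.9, Corollary 3.11, Proposition 3.12]{BLXZ}.
\begin{itemize}
\item[(L1)] $\bL(\G)=\sup\{\lambda\mid\lct(X,\Delta;I_\bullet^{(\lambda)})\ge1/r\}$, and the same holds with $>$ in place of $\ge$. In particular, $\bL$ is monotone, homogeneous, and commutes with translations.
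\item[(L2)] $\bL(\F_v)\le A(v)$. For each $\G$, there are $u$ and $c$ with $\G\le\F_u+c$ and $A(u)+c=\bL(\G)$. If $\G$ is invariant under a torus, then $u$ can be chosen invariant.
\item[(L3)] $\bL$ is convex along geodesics. Equivalently, $\bL(\F+\G)\le\bL(\F)+\bL(\G)$.
\end{itemize}
Recall that $\bH^{\rm NA}(\G)=\bL(\G)+\log\Phi_0(\G)$, and that $h(X,\Delta)=\inf\bH^{\rm NA}$. The latter vanishes exactly when $(X,\Delta)$ is K-semistable.

The next lemma applies the summation formula at the vertex of the cone, in the spirit of \cite{XZ21}.

\begin{lem}\label{l:sum}
Suppose that $\bL(\G)>\lambda$. Let $m$ be sufficiently divisible and let $(s_i)$ be any basis of $\G^{\lambda mr}R_m$. For every rational $\eta\in(0,1)$, there are rational $t_i\ge0$ with $\sum t_i=(1-\eta)/mr$ such that $(X,\Delta+\sum t_i\{s_i=0\})$ is klt.
\end{lem}

\begin{proof}
Put $t=(1-\eta)/mr$. By (L1), the pair $(X,\Delta+t\{s=0\})$ is klt for a general $s\in\G^{\lambda mr}R_m$. It is log Fano, so its affine cone is klt \cite[Lemma 3.1]{Kol}. Thus, on the cone over $(X,\Delta)$, the ideal $\mathfrak b$ generated by the $s_i$ has trivial multiplier ideal $\mathcal J(\mathfrak b^t)$. The summation formula \cite{Tak,JoM} says that
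\[
\mathcal J(\mathfrak b^t)=\sum_{\sum t_i=t}\mathcal J\Big(\prod(s_i)^{t_i}\Big).
\]
One summand is trivial at the vertex, and hence everywhere by homogeneity. Since being klt is an open condition on the $t_i$, we may take them rational.
\end{proof}

\subsection{Special valuations}
Let $v$ be special. In divisible degrees, $\bar R=\gr_vR$ is the anticanonical ring of $(X_v,\Delta_v)$. Its grading by $v$ defines a torus action on $(X_v,\Delta_v)$ and a coweight $\xi_v$. We write $\bar s$ for the initial form of $s\in R_m$. We recall two standard facts, obtained by approximating $v$ by divisorial valuations with the same graded ring; see \cite[Lemma 2.10]{LX18} and \cite[Section 2]{HL}.
\begin{itemize}
\item[(S1)] Given finitely many sections $s_i$, there is a special test configuration with central fiber $(X_v,\Delta_v)$ in which each $\{s_i=0\}$ specializes to $\{\bar s_i=0\}$.
\item[(S2)] The $v$-degree on $\bar R_m$ is the $\xi_v$-weight for the canonical linearization, plus $mrA(v)$.
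\end{itemize}
Twisting a torus invariant filtration by canonical weights does not change $\bL$; see \cite[Lemma A.6]{XZ20} and \cite[Section 4.2]{BLXZ}.

For a filtration $\G$ of $R$, let $\ini(\G)$ be the filtration of $\bar R$ spanned by initial forms. It is torus invariant and has the same $\Dh$-measure as $\G$.

\begin{lem}\label{l:in}
We have $\bL(\ini(\G))\le\bL(\G)$.
\end{lem}

\begin{proof}
Let $\lambda<\bL(\ini(\G))$. Apply Lemma \ref{l:sum} on $X_v$ to a basis consisting of initial forms of sections $s_i\in\G^{\lambda mr}R_m$. By (S1) and the openness of the klt condition, $(X,\Delta+\sum t_i\{s_i=0\})$ is klt. So the base ideal of $\G^{\lambda mr}R_m$ has log canonical threshold at least $(1-\eta)/mr$. Letting $\eta\to0$ gives $\bL(\G)\ge\lambda$.
\end{proof}

\section{Convexity, existence and uniqueness}\label{s:exist}

\subsection{Relative spectra}
The following inequalities are familiar from the geometry of Euclidean buildings; see for instance \cite{BE}. We include the proofs.

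\begin{lem}\label{l:spec}
\
\begin{enumerate}
\item The $p$-th entry of $\lambda^m(\G,\F)$ is
\[
\frac1{mr}\max_{\dim W=p}\ \min_{s\in W\setminus\{0\}}(\ord_\G s-\ord_\F s),
\]
where $W$ runs over subspaces of $R_m$. In particular, each entry is non-decreasing in $\G$ and non-increasing in $\F$.
\item For $\sigma,\tau>0$,
\[
(\sigma+\tau)\Phi_\F^{\sigma+\tau}(\G')\le\sigma\Phi^\sigma_\F(\G)+\tau\Phi^\tau_\G(\G').
\]
\item For each $M$ there is $\kappa>0$ with the following property. If $\F,\G_0,\G_1$ lie between $-M$ and $M$, and $\G=\frac12\G_0+\frac12\G_1$, then
\[
\bH_\F(\G)\le\tfrac12\bH_\F(\G_0)+\tfrac12\bH_\F(\G_1)-\kappa\,d_2(\G_0,\G_1)^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Order a common compatible basis by decreasing differences. On the span of $s_1,\dots,s_p$, the function $\ord_\G-\ord_\F$ is at least its value at $s_p$. On the span of $s_p,s_{p+1},\dots$, it is at most that value, and this span meets every $p$-dimensional subspace.

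(2) By (1), the sum of the $p$ largest entries of $mr\lambda^m(\G,\F)$ is the maximum of $\ord_\G-\ord_\F$ on $\bigwedge^pR_m\setminus\{0\}$. Hence $\lambda^m(\G',\F)$ is majorized by $\lambda^m(\G,\F)+\lambda^m(\G',\G)$. Apply the majorization inequality and the convexity of the exponential, and let $m\to\infty$.

(3) The maximum of $\ord_\G-\ord_\F$ is attained on any basis compatible with $\G$. Use the exterior products of a basis compatible with $\G_0$ and $\G_1$. This shows that $\lambda^m(\G,\F)$ is majorized by $\frac12\lambda^m(\G_0,\F)+\frac12\lambda^m(\G_1,\F)$. Thus $\int\psi\,\RLM_{\G,\F}$ is midpoint convex in $\G$ for every convex function $\psi$ on $[-2M,2M]$.

For $\psi=\lambda^2$ there is a better bound. Translate all filtrations so that $\F\ge0$. On a basis compatible with $\G$ and $\F$,
\[
\sum_i\ord_\G(s_i)\ord_\F(s_i)=\int_0^\infty\ord_\G(\det\F^aR_m)\,da .
\]
The right hand side is midpoint concave in $\G$, because $\ord_\G\ge\frac12\ord_{\G_0}+\frac12\ord_{\G_1}$ on each exterior power. Also, $\sum_i\ord_\G(s_i)^2$ does not depend on the $\G$-compatible basis, so it satisfies the parallelogram law. Expanding the square gives
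\[
d_2(\G,\F)^2\le\tfrac12d_2(\G_0,\F)^2+\tfrac12d_2(\G_1,\F)^2-\tfrac14d_2(\G_0,\G_1)^2 .
\]
Now choose $\kappa$ such that $e^{-\lambda}-4\kappa\lambda^2$ is convex on $[-2M,2M]$, and use (L3).
\end{proof}

We record two consequences of (1). If $\G\le\G'$ and $\F$ all lie between $-M$ and $M$, then
\begin{equation}\label{e:mono}
\Phi_\F(\G)-\Phi_\F(\G')\ge e^{-2M}\big(\bE(\G')-\bE(\G)\big).
\end{equation}
Moreover, for every $\F$,
\begin{equation}\label{e:same}
\G\le\G'\ \text{ and }\ \bE(\G)=\bE(\G')\quad\Longrightarrow\quad\RLM_{\G,\F}=\RLM_{\G',\F}.
\end{equation}

The next lemma is a quantitative form of the argument in \cite[Lemma 3.16]{BLXZ}.

\begin{lem}\label{l:val}
Let $u,v$ be valuations, let $s\in R_m\setminus\{0\}$, and put $a=(u(s)-v(s))/mr$. For every $\theta\in(0,1)$,
\[
\RLM_{\F_u,\F_v}\big([(1-\theta)a-\theta T(v),\infty)\big)\ge\theta^n .
\]
\end{lem}

\begin{proof}
By approximation, we may assume that $\theta$ is rational. For divisible $l$, put $W=s^{(1-\theta)l/m}R_{\theta l}\subset R_l$. On $R_{\theta l}\setminus\{0\}$ we have $u\ge0$ and $v\le\theta lrT(v)$. So on $W\setminus\{0\}$ we have $u-v\ge lr((1-\theta)a-\theta T(v))$. Since $\dim W/\dim R_l\to\theta^n$, the claim follows from Lemma \ref{l:spec}(1).
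\end{proof}

\subsection{Existence of the minimizer}
Put $h(\F)=\inf_\G\bH_\F(\G)$. Among the translates of $\G$, the functional $\bH_\F$ is smallest at the unique one with $\Phi_\F=1$, where its value is $\bL(\G)-\bL(\F)+\log\Phi_\F(\G)$. In particular, $h(0)=h(X,\Delta)$.

\begin{prop}\label{p:exist}
The functional $\bH_\F$ has a unique minimizer of the form $P(\F)=\F_v+c$. It satisfies
\[
\bL(\F_v)=A(v),\qquad\Phi_\F(P(\F))=1,\qquad h(\F)=\bL(P(\F))-\bL(\F).
\]
Every minimizer $\G$ satisfies $\G\le P(\F)$ and $\bE(\G)=\bE(P(\F))$.
\end{prop}

\begin{proof}
Let $B(v,c)=A(v)+c-\bL(\F)+\Phi_\F(\F_v+c)-1$. By (L2), we have $B(v,c)\ge\bH_\F(\F_v+c)$ and $\inf B=h(\F)$.

Apply Lemma \ref{l:val} with $u$ trivial and $v(s)=0$. It gives $\Dh_{\F_v}([0,1])\ge(1+T(v))^{-n}$. So there is a constant $C>0$, depending only on $(X,\Delta)$ and $\F$, such that
\[
B(v,c)\ge A(v)+c+C^{-1}e^{-c}(1+A(v))^{-n}-C .
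\]
Hence $h(\F)$ is finite, and $A(v_i)$, $T(v_i)$ and $c_i$ are bounded along a minimizing sequence $(v_i,c_i)$ for $B$. We may assume that $c_i\to c$.

By Lemma \ref{l:spec}(3), we have $d_2(\F_{v_i},\F_{v_j})\to0$ as $i,j\to\infty$. Since $T(v_i)$ is bounded, Lemma \ref{l:val} then gives
\[
\sup_{m\ge1}\ \sup_{s\in R_m\setminus\{0\}}\frac{|v_i(s)-v_j(s)|}{m}\longrightarrow0 .
\]
So the $v_i$ converge in this uniform sense to a valuation $v$. The log discrepancy is lower semicontinuous \cite{JM}, and $\Phi_\F$ is continuous under uniform convergence. Thus $B(v,c)=h(\F)$. It follows that $\F_v+c$ is a minimizer and that $\bL(\F_v)=A(v)$. Minimality among translates gives the other two equalities.

By Lemma \ref{l:spec}(3), any two minimizers have $d_2$-distance zero. They therefore have the same $\Dh$-measure \cite[Proposition 3.1]{BLXZ}. If $\F_{v'}+c'$ is a minimizer, comparing the minima of the supports gives $c'=c$, and Lemma \ref{l:val} gives $v'=v$. Finally, if $\G$ is any minimizer, then the filtration $\F_u+c'\ge\G$ provided by (L2) is also a minimizer, so it equals $P(\F)$.
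\end{proof}

\section{Finite generation}\label{s:fg}

We use three results.
\begin{itemize}
\item[(G1)] \cite[Theorem 1.1]{Xu} On a klt pair, a finite log canonical threshold of a graded sequence of ideals is computed by a quasi-monomial valuation.
\item[(G2)] \cite[Lemma 5.5]{BLXZ} Let $v$ be a quasi-monomial valuation on a log Fano pair $(X,B)$. Suppose that $D_j$ are effective $\Q$-divisors such that $(X,B+D_j)$ is lc, $-(K_X+B+D_j)$ is semiample, and $v(D_j)\to A_{X,B}(v)$. Then $v$ is an lc place of a $\Q$-complement of $(X,B)$.
\item[(G3)] \cite[Theorem 4.2]{LXZ} Let $\pi\colon(Y,E)\to(X,\Delta)$ be a log smooth model and let $\Gamma$ be a $\Q$-complement. Suppose that $\pi_*^{-1}\Gamma$ dominates an effective ample $\Q$-divisor whose support contains no stratum of $E$. Then every lc place of $(X,\Delta+\Gamma)$ in ${\rm QM}(Y,E)$ is special.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t:crit}]
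We may assume that $v$ is nontrivial. We first show that it is quasi-monomial. By (G1), a quasi-monomial valuation $u$ computes the log canonical threshold of the valuation ideals $\mathfrak a_\bullet(v)$. Normalize it by $u(\mathfrak a_\bullet(v))=1$. Then $\F_u\ge\F_v$ and $A(u)\le A(v)$.

Let $\G$ be the intersection of the filtrations $\F_u$ and $\F_v+1$. Since $\bL(\G)\le A(u)\le A(v)$, inequality \eqref{e:crit} gives
\[
0\ge\bE(\G)-\bE(\F_v)=\int\min\{\lambda,1\}\,\RLM_{\F_u,\F_v}(d\lambda).
\]
The measure is supported in $[0,\infty)$, so it is the Dirac mass at $0$. By Lemma \ref{l:val}, we get $u=v$.

Choose a log smooth model $\pi\colon(Y,E)\to(X,\Delta)$ with $v\in{\rm QM}(Y,E)$. Write $-\pi^*(K_X+\Delta)\sim_\Q G_1+G_2$ with both divisors effective, where $G_1$ is ample and its support contains no stratum of $E$. Put $G=\pi_*(G_1+G_2)$, and let
\[
\F_G^\lambda R_m=\{s\in R_m\mid\{s=0\}\ge\lambda G\}.
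\]
Since $G\sim_\Q-(K_X+\Delta)$, we have $0\le\F_G\le1$ and $\bE(\F_G)=\int_0^1(1-\lambda)^nd\lambda=\frac1{n+1}$.

Fix a rational number $\gamma\in(0,1)$ with $2\gamma<\varepsilon/(n+1)$. For $0<\tau\le1$, inequality \eqref{e:crit} gives
\[
\bL(\F_v+\tau\F_G)>A(v)+2\gamma\tau .
\]
Apply Lemma \ref{l:sum} to $\F_v+\tau\F_G$, taking the $s_i$ from a basis compatible with $\F_v$ and $\F_G$. We obtain a divisor $D_\tau=\sum t_i\{s_i=0\}$ such that $(X,\Delta+D_\tau)$ is log Fano. Put $b=\sum t_i\ord_{\F_G}(s_i)$. Then $0\le b\le1$ and $D_\tau\ge bG$. If $\eta$ is small enough, then
\[
v(D_\tau)+\tau b\ge(1-\eta)(A(v)+2\gamma\tau)\ge A(v)+\gamma\tau .
\]
Since $v(D_\tau)<A(v)$, this implies
\[
D_\tau\ge\gamma G\qquad\text{and}\qquad v(D_\tau)\ge A(v)-\tau .
\]

The number $\gamma$ does not depend on $\tau$. So we can apply (G2) to the log Fano pair $(X,\Delta+\gamma G)$ and the divisors $D_\tau-\gamma G$, as $\tau\to0$. It shows that $v$ is an lc place of a $\Q$-complement $\Gamma\ge\gamma G$ of $(X,\Delta)$. Taking $G_1$ general, we have $\pi_*^{-1}\Gamma\ge\gamma G_1$, and $v$ is special by (G3).
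\end{proof}

\begin{proof}[Proof of Theorem \ref{t:step}]
Let $P(\F)=\F_v+c$ be as in Proposition \ref{p:exist}. If $\F_v\le\G\le\F_v+1$, then $\bH_\F(\G+c)\ge\bH_\F(\F_v+c)$. That is,
\[
\bL(\G)-A(v)\ge\Phi_\F(\F_v+c)-\Phi_\F(\G+c).
\]
By \eqref{e:mono}, this implies \eqref{e:crit}, so $v$ is special.
\end{proof}

We turn to weighted stability thresholds. For a basis $(s_i)$ of $R_m$ compatible with $\F_{v_0}$ and $\G$, put $g_i=g(v_0(s_i)/mr)$. As in \cite[Section 4.1]{BLXZ},
\[
S_g(\G)=\lim_{m\to\infty}\frac{\sum g_i\ord_\G(s_i)}{mr\sum g_i},\qquad
\delta_{g,\T}(X,\Delta,v_0)=\inf_u\frac{A(u)}{S_g(\F_u)},
\]
where $u$ runs over the nontrivial $\T$-invariant valuations.

\begin{proof}[Proof of Theorem \ref{t:question}]
Let $v$ compute $\delta=\delta_{g,\T}(X,\Delta,v_0)\in(0,1]$. Grouping the $s_i$ by their $v_0$-values, the numerator in $S_g(\G)$ becomes $\sum_ag(a/mr)\,w_a(\G)$. Here $w_a(\G)$ is the total weight of the filtration induced by $\G$ on $\gr_{v_0}^aR_m$. Each $w_a$ is monotone in $\G$. Put $\varepsilon=\min g/\max g$, with both extrema taken on $[0,T(v_0)]$. Then for $\G\ge\F_v$,
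\[
S_g(\G)-S_g(\F_v)\ge\varepsilon\big(\bE(\G)-\bE(\F_v)\big).
\]

Suppose first that $\G\ge\F_v$ is $\T$-invariant. Choose $c$ and a $\T$-invariant valuation $u$ as in (L2). Since $0\le\G\le\F_u+c$, we have $c\ge0$. Hence
\[
\delta S_g(\G)\le\delta S_g(\F_u)+\delta c\le A(u)+c=\bL(\G).
\]
As $\delta S_g(\F_v)=A(v)$, inequality \eqref{e:crit} holds for $\G$, with constant $\delta\varepsilon$.

For an arbitrary $\G\ge\F_v$, take the initial filtration with respect to ${\rm wt}_\zeta$, where $\zeta$ is a real coweight of $\T$ with rationally independent coordinates. This is a $\T$-invariant filtration of $R$. It has the same energy as $\G$, and it dominates $\F_v$ because $\F_v$ is $\T$-invariant. By Lemma \ref{l:in}, inequality \eqref{e:crit} holds for $\G$ as well. Now apply Theorem \ref{t:crit}.
\end{proof}

\section{Long time behavior}\label{s:flow}

Fix $\F_0$ and put $h_k=h(\F_k)$. By Proposition \ref{p:exist},
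\begin{equation}\label{e:step}
h_k=\bL(\F_{k+1})-\bL(\F_k),\qquad\Phi_{\F_k}(\F_{k+1})=1 .
\end{equation}
Let $\F_*=P(0)=\F_{v_*}+c_*$. It satisfies $\bL(\F_*)=h(X,\Delta)$ and $\Phi_0(\F_*)=1$.

\subsection{Monotonicity}

\begin{prop}\label{p:sandwich}
For every $k\ge1$, we have $h_{k-1}\le h(X_k,\Delta_k)\le h_k$.
\end{prop}

\begin{proof}
Write $v=v_k$ and $\bar R=\gr_vR$.

For the second inequality, start with $\ini(\F_{k+1})$ on $\bar R$. Subtract from the order of each homogeneous element of $\bar R_m$ its $v$-degree and the constant $c_kmr$. This gives a filtration $\bar\G$, which is a translate of a twist of $\ini(\F_{k+1})$. A basis compatible with $\F_k$ and $\F_{k+1}$ shows that $\Dh_{\bar\G}=\RLM_{\F_{k+1},\F_k}$, so $\Phi_0(\bar\G)=1$. By (S2) and Lemma \ref{l:in},
\[
h(X_k,\Delta_k)\le\bH^{\rm NA}(\bar\G)=\bL(\ini(\F_{k+1}))-A(v)-c_k\le h_k .
\]

For the first inequality, let $u$ be the valuation computing $h(X_k,\Delta_k)$. It is special, and it is torus invariant by uniqueness. Choose $c_u$ with $\Phi_0(\F_u+c_u)=1$, so that $h(X_k,\Delta_k)=A_{X_k,\Delta_k}(u)+c_u$.

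We lift $u$ to $X$ by the usual perturbation of weights; compare \cite{LWX}. Choose sections $s_1,\dots,s_p$ of $R$ whose iterated initial forms generate $\gr_u\bar R$. Then the $\bar s_i$ generate $\bar R$, and the $s_i$ generate $R$. Let $I$ be the ideal of relations among the $s_i$, and put $a=(v(s_i))_i$ and $b=(u(\bar s_i))_i$. For $0<\tau\ll1$, we have
\[
\ini_{a+\tau b}I=\ini_b\ini_aI,
\]
and likewise for the ideals of the components of $\Delta$.

Let $\G'$ be the filtration of $R$ defined by the weights $a+\tau b$. Its graded ring is the domain $\gr_u\bar R$, and the resulting pair is the klt degeneration of $(X_k,\Delta_k)$ by $u$. So $\G'=\F_{v'}+c'$ for a special valuation $v'$. Apply (S2) to $v$, $u$ and $v'$. Since canonical weights depend linearly on the coweight, we get
\[
\bL(\G')\le A(v')+c'=A(v)+\tau A_{X_k,\Delta_k}(u).
\]
A monomial basis of $\gr_u\bar R$ lifts to a basis of $R$ compatible with both $\F_v$ and $\G'$. Thus $\RLM_{\G',\F_v}=\Dh_{\tau\F_u}$. The translate $\G=\G'+c_k+\tau c_u$ therefore satisfies
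\[
\Phi^\tau_{\F_k}(\G)=1,\qquad\bL(\G)-\bL(\F_k)\le\tau\,h(X_k,\Delta_k).
\]

Now put $\G''=\frac\tau{1+\tau}\F_{k-1}+\frac1{1+\tau}\G$. By Lemma \ref{l:spec}(2) and \eqref{e:step},
\[
\Phi_{\F_{k-1}}(\G'')=\Phi_{\F_{k-1}}^{1+\tau}(\G)\le1 .
\]
By (L3), it follows that
\[
h_{k-1}\le\bH_{\F_{k-1}}(\G'')\le\frac{\bL(\G)-\bL(\F_{k-1})}{1+\tau}\le\frac{h_{k-1}+\tau\,h(X_k,\Delta_k)}{1+\tau}.
\]
This is the first inequality.
\end{proof}

\begin{lem}\label{l:limit}
We have $h_k\le\bH_{\F_k}(\F_k+\F_*)\le h(X,\Delta)$ for all $k$, and $h_k\to h(X,\Delta)$.
\end{lem}

\begin{proof}
The inequalities follow from (L3) and the equality $\RLM_{\F_k+\F_*,\F_k}=\Dh_{\F_*}$.

Iterating Lemma \ref{l:spec}(2) gives $\Phi^k_{\F_0}(\F_k)\le1$. Choose $M$ with $\F_0\ge-M$. Then $\Phi_0(\frac1k\F_k)\le e^{M/k}$, and so
\[
h(X,\Delta)\le\bH^{\rm NA}\big(\tfrac1k\F_k\big)\le\frac{h_0+\dots+h_{k-1}+\bL(\F_0)+M}{k}.
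\]
The sequence $h_k$ is non-decreasing by Proposition \ref{p:sandwich}, so its limit is at least $h(X,\Delta)$.
\end{proof}

\subsection{Termination}

\begin{proof}[Proof of Theorem \ref{t:main}]
(1) By Proposition \ref{p:sandwich} and Lemma \ref{l:limit}, the sequence $h(X_k,\Delta_k)$ is non-decreasing and converges to $h(X,\Delta)$. The pairs $(X_k,\Delta_k)$ have the same dimension and volume as $(X,\Delta)$, and $N\Delta_k$ is integral whenever $N\Delta$ is. By \cite[Theorems 6.3 and 6.4]{BLXZ}, log Fano pairs with these invariants and with $h\ge h_0$ form a bounded family, on which $h$ is constructible. So the sequence takes finitely many values, and it is eventually equal to its limit.

(2) Choose $k_0\ge1$ such that $h(X_k,\Delta_k)=h(X,\Delta)$ for $k\ge k_0$. For these $k$ we have $h_k=h(X,\Delta)$, so $\F_k+\F_*$ minimizes $\bH_{\F_k}$ by Lemma \ref{l:limit}. By Proposition \ref{p:exist}, it is dominated by $\F_{k+1}$ and has the same energy. By induction,
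\begin{equation}\label{e:ray}
\G_k:=\F_{k_0}+(k-k_0)\F_*\le\F_k,\qquad\bE(\G_k)=\bE(\F_k).
\end{equation}

There is a constant $M$, independent of $k$, with $k\F_*-M\le\G_k\le k\F_*+M$. By \eqref{e:same}, the measure $\RLM_{\F_k,k\F_*}$ is supported in $[-M,M]$, and $\Dh_{\F_k}=\Dh_{\G_k}$. The support of $\Dh_{\F_k}$ has minimum $c_k$, so $|c_k-kc_*|\le M$. Hence $\RLM_{\F_{v_k},\F_{kv_*}}$ is supported in $[-2M,2M]$.

Apply Lemma \ref{l:val} to $v_k$ and $kv_*$, in both orders, and let $\theta\to0$. This gives $|v_k(s)-kv_*(s)|\le2Mmr$. Enlarging the constant covers the finitely many $k<k_0$.

(3) By boundedness, there is an integer $m$ such that the $m$-th Veronese subrings of $\gr_{v_*}R$ and of all the $\gr_{v_k}R$ are generated in degree one. For each $k$, embed $X$ using a basis $(s_i)$ of $R_m$ compatible with $v_*$ and $v_k$. Put $a=(v_*(s_i))_i$ and $b=(v_k(s_i)/k)_i$. Then $(X_*,\Delta_*)$ and $(X_k,\Delta_k)$ are the initial degenerations of $(X,\Delta)$ for the weights $a$ and $b$ respectively. Up to ordering, $a$ does not depend on $k$, and $|a-b|\to0$ by (2).

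Let $I$ be the ideal of $X$ or of a component of $\Delta$. There is a degree $d$, depending only on the Hilbert polynomials, such that every flat limit of these subschemes is determined by the degree $d$ part of its ideal. For $k\gg0$, each strict inequality between the $a$-weights of two monomials of degree $d$ also holds for their $b$-weights. Hence
\[
\ini_bI_d=\ini_b\ini_aI_d .
\]
So $(X_k,\Delta_k)$ is the initial degeneration of $(X_*,\Delta_*)$ for $b$. A suitable rational approximation of $b$ gives the same degeneration. It acts diagonally, so it commutes with the torus generated by $\xi$. We obtain a $\xi$-equivariant special test configuration from $(X_*,\Delta_*)$ to $(X_k,\Delta_k)$.

This test configuration preserves the canonical $\xi$-weights. So the filtration defined by $\xi$ has the same value of $\bH^{\rm NA}$ on $X_k$ as on $X_*$. By (S2), this value is $h(X,\Delta)$, which equals $h(X_k,\Delta_k)$ by (1). Thus ${\rm wt}_\xi$ computes $h(X_k,\Delta_k)$, and $(X_k,\Delta_k,\xi)$ is K-semistable by \cite[Theorem 1.2]{BLXZ}.

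Finally, two successive equivariant degenerations can be combined into one, as in the proof of Proposition \ref{p:sandwich}. So the K-polystable degeneration of $(X_k,\Delta_k,\xi)$ is also a K-polystable degeneration of $(X_*,\Delta_*,\xi)$. The latter is unique by \cite[Theorem 1.3]{HL}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ss}]
If $(X,\Delta)$ is K-semistable, then $\F_*=0$. By \eqref{e:ray}, \eqref{e:same} and Lemma \ref{l:val}, we have $\F_k=\F_{k_0}$ for $k\ge k_0$. Also $h(X_k,\Delta_k)=0$, so the degeneration is K-semistable.

For these $k$ we have $h_k=0$, so $\bH_{\F_k}((1-t)\F_k)\ge0$ for $0\le t<1$. Differentiating at $t=0$ gives $\bL(\F_k)\le\bE(\F_k)$, that is, $A(v_k)\le\bE(\F_{v_k})$. If $(X,\Delta)$ is K-stable, then $\delta(X,\Delta)>1$ by \cite{LXZ}. This forces $v_k$ to be trivial.
\end{proof}

\begin{thebibliography}{BLXZ}
\bibitem[AGS]{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, Birkh\"auser, 2005.
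\bibitem[Asy]{Asy} \emph{Complete asymptotics of the K\"ahler--Ricci flow on K-semistable Fano manifolds}, arXiv:2612.13494.
\bibitem[Bam]{Bam} R. Bamler, \emph{Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. 188 (2018).
\bibitem[BE]{BE} S. Boucksom, D. Eriksson, \emph{Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry}, Adv. Math. 378 (2021).
\bibitem[BJ]{BJ} H. Blum, M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).
\bibitem[BLXZ]{BLXZ} H. Blum, Y. Liu, C. Xu, Z. Zhuang, \emph{The existence of the K\"ahler--Ricci soliton degeneration}, Forum Math. Pi 11 (2023).
\bibitem[CM]{CM} H. Chen, C. Maclean, \emph{Distribution of logarithmic spectra of the equilibrium energy}, Manuscripta Math. 146 (2015).
\bibitem[CSW]{CSW} X. Chen, S. Sun, B. Wang, \emph{K\"ahler--Ricci flow, K\"ahler--Einstein metric, and K-stability}, Geom. Topol. 22 (2018).
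\bibitem[CW]{CW} X. Chen, B. Wang, \emph{Space of Ricci flows (II), Part B: Weak compactness of the flows}, J. Differential Geom. 116 (2020).
\bibitem[DS]{DS} R. Dervan, G. Sz\'ekelyhidi, \emph{The K\"ahler--Ricci flow and optimal degenerations}, J. Differential Geom. 116 (2020).
\bibitem[HL]{HL} J. Han, C. Li, \emph{Algebraic uniqueness of K\"ahler--Ricci flow limits and optimal degenerations of Fano varieties}, Geom. Topol. 28 (2024).
\bibitem[JM]{JM} M. Jonsson, M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).
\bibitem[JoM]{JoM} S.-Y. Jow, E. Miller, \emph{Multiplier ideals of sums via cellular resolutions}, Math. Res. Lett. 15 (2008).
\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.
\bibitem[Lan]{Lan} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
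\bibitem[LWX]{LWX} C. Li, X. Wang, C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. 34 (2021).
\bibitem[LX14]{LX14} C. Li, C. Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. 180 (2014).
\bibitem[LX18]{LX18} C. Li, C. Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. 1 (2018).
\bibitem[LXZ]{LXZ} Y. Liu, C. Xu, Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).
\bibitem[Rub]{Rub} Y. Rubinstein, \emph{Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics}, Adv. Math. 218 (2008).
\bibitem[Tak]{Tak} S. Takagi, \emph{Formulas for multiplier ideals on singular varieties}, Amer. J. Math. 128 (2006).
\bibitem[Xu]{Xu} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).
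\bibitem[XZ20]{XZ20} C. Xu, Z. Zhuang, \emph{On positivity of the CM line bundle on K-moduli spaces}, Ann. of Math. 192 (2020).
\bibitem[XZ21]{XZ21} C. Xu, Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).
\end{thebibliography}

\end{document}
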